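\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathptmx}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathrm d}
\newcommand{\F}{\mathcal F}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\depth}{\operatorname{depth}}
\def\paragraph#1{\subsubsection*{\bf #1}}

\begin{document}

\title[Quadratic forms with algebraic coefficients]{Nearly square-root error terms for quadratic forms with algebraic coefficients}
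\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Q$ be a quadratic form in $g$ variables whose coefficients are real algebraic numbers satisfying no rational relation of low degree. We bound the finite theta sums of length $N$ of all the real multiples $tQ$, with $N^{-1}\le|t|\le N^A$, by $N^{g/2+\sqrt{(A+1)/2}}$. As an application we obtain the error term $O(N^{(g+\sqrt g)/2})$ in the lattice point problem for ellipsoids, in the quantitative Oppenheim problem, and for the discrepancy of $Q$ modulo one. The leading term $g/2$ of this exponent is optimal. The known estimates for such forms save only a bounded power of $N$. The proof applies Schmidt's subspace theorem in a single weight space of a large symplectic module, which eliminates $t$, and controls all exceptional subspaces by means of the Casimir operator.
\end{abstract}

\maketitle
\tableofcontents

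\section{Introduction}

Most questions on the values of a real quadratic form $Q[u]=u^\top Qu$ at the points of $\Z^g$ lead, by Fourier analysis, to the finite theta sums
\begin{equation}\label{eq:S}
S(tQ,\ell;N)=\sum_{u\in\Z^g\cap[0,N]^g}e\bigl(t\,Q[u]+\ell\cdot u\bigr),
\end{equation}
where $t\in\R$, $\ell\in\R^g$ and $e(s)=\exp(2\pi is)$.

Cosentino and Flaminio \cite{CF} treated these sums as Birkhoff sums for an action of $\R^g$ on a Heisenberg nilmanifold. They bounded them by the height of a trajectory in the Siegel modular variety, and obtained the estimate $O(N^{g/2+\varepsilon})$ for a fixed form satisfying a Roth condition. Marklof and Welsh \cite{MW} later sharpened their almost sure bounds.

To count the points where $Q$ falls in an interval one needs much more: a bound for the whole line of forms $tQ$, with $t$ as large as a power of $N$. No Diophantine condition holds at all points of this line, which meets, for instance, every hyperplane $\{X_{11}=k\}$. The problem of the error term in such counts is mentioned in \cite{CF}, in connection with the work of G\"otze and Margulis, as lying deeper than the estimate of a single theta sum. In this article we solve it, up to a term of lower order in the exponent, for a dense and explicit class of algebraic forms.

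\paragraph{Theta sums along a line}
Throughout, $g\ge3$ and $D=g(g+1)/2$.

\begin{definition}\label{def:ind}
A real symmetric $g\times g$ matrix $Q$ with algebraic entries is \emph{$m$-independent} if no non-zero homogeneous polynomial in $D$ variables, with rational coefficients and degree at most $m$, vanishes at $(Q_{ab})_{a\le b}$. We call $Q$ \emph{admissible} if it is $g^{13}$-independent.
\end{definition}

For example, let $p_{ab}$ $(a\le b)$ be distinct primes, let $c_{ab}$ be non-zero rationals and let $M>g^{13}$ be an integer. By Besicovitch's theorem \cite{Bes}, the matrix with entries $Q_{ab}=c_{ab}\,p_{ab}^{1/M}$ is admissible. Admissible forms are thus dense in every signature. They are non-degenerate, since the determinant has degree $g$.

\begin{theorem}\label{thm:theta}
Let $Q$ be admissible and let $A\ge0$. There is a constant $C=C(Q,A)$ such that
\[
|S(tQ,\ell;N)|\le C\,N^{\frac g2+\sqrt{\frac{A+1}2}}
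\]
for all $N\ge1$, all $\ell\in\R^g$ and all real $t$ with $N^{-1}\le|t|\le N^A$.
\end{theorem}

For fixed $A$ the loss with respect to square-root cancellation is bounded independently of the dimension. Its slow growth in $A$ allows us to take $A$ close to $g/2$, which is what the applications require.

\paragraph{Values of quadratic forms}
Our main counting result holds in any signature, and is uniform in the interval and in the centre.

\begin{theorem}\label{thm:count}
Let $g\ge4$, let $Q$ be admissible and let $W\in C_c^\infty(\R^g)$. For all $N\ge1$, $z\in\R^g$ and $a<b$,
\[
\sum_{\substack{u\in\Z^g\\ a\le Q[u-z]\le b}}W\Bigl(\frac{u-z}N\Bigr)=\int_{a\le Q[x]\le b}W\Bigl(\frac xN\Bigr)\,\D x+O_{Q,W}\bigl(N^{(g+\sqrt g)/2}\bigr).
\]
\end{theorem}

\begin{corollary}\label{cor:values}
Let $g\ge4$ and let $Q$ be admissible.
\begin{itemize}
\item If $Q$ is positive definite then, uniformly in $z\in\R^g$ and $R\ge1$,
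\[
\#\{u\in\Z^g: Q[u-z]\le R^2\}=\operatorname{vol}\{Q\le1\}\,R^g+O_Q\bigl(R^{(g+\sqrt g)/2}\bigr).
\]
\item If $Q$ is indefinite, there are constants $c,C>0$ such that, for $N\ge 1$, every subinterval of $[-cN^2,cN^2]$ of length $CN^{2-(g-\sqrt g)/2}$ contains a value $Q[u]$ with $u\in\Z^g$ and $0<|u|\le N$.
\end{itemize}
\end{corollary}

\begin{theorem}\label{thm:disc}
Let $g\ge4$ and let $Q$ be admissible. For all integers $N\ge1$, all $\ell\in\R^g$ and all arcs $I\subset\R/\Z$,
\[
\#\{u\in\Z^g\cap[0,N]^g: Q[u]+\ell\cdot u\in I \bmod 1\}=|I|\,(N+1)^g+O_Q\bigl(N^{(g+\sqrt g)/2}\bigr).
\]
\end{theorem}

By Koksma's inequality, Theorem \ref{thm:disc} bounds the sums $\sum_u\varphi(Q[u]+\ell\cdot u)$ for every function $\varphi$ of bounded variation and mean zero on the circle. These are the Birkhoff sums of \cite[\S5.3]{CF}, where $\varphi$ must have about $g^2/4$ derivatives.

The exponent cannot be lower than $(g-1)/2$ in the ellipsoid problem, by a theorem of Landau \cite{Lan}. It cannot be lower than $g/2$ in Theorems \ref{thm:theta} and \ref{thm:disc}, as one sees from the mean square of \eqref{eq:S} over $\ell$. Our exponent $(g+\sqrt g)/2$ is therefore asymptotically optimal as $g\to\infty$.

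\paragraph{Earlier results}
For every ellipsoid the remainder is $O(R^{g-2})$, and for irrational ones it is $o(R^{g-2})$. This was proved by Bentkus and G\"otze \cite{BG} for $g\ge9$ and by G\"otze \cite{Go} for $g\ge5$. For irrational indefinite forms with $g\ge 5$, the asymptotic formula, with main term of order $N^{g-2}$, is due to Eskin, Margulis and Mozes \cite{EMM}. Buterus, G\"otze, Hille and Margulis \cite{BGHM} made it effective, and obtained power savings for Diophantine forms, a class which contains the irrational algebraic forms. These savings stay bounded as $g$ grows. For a form of Diophantine type $\kappa$, their bound for the gaps between values is $N^{-\nu+\varepsilon}$ with
\[
\nu=\frac{2g-8}{2g+3\kappa g-4\kappa}<1 .
\]
Corollary \ref{cor:values} replaces $\nu$ by $(g-\sqrt g)/2-2$. This number is positive for $g\ge7$.

Savings proportional to $g$ are classical for \emph{almost all} forms: see Jarn\'\i k \cite{Ja} and Schmidt \cite{Sch60} for the remainder $O(R^{g/2+\varepsilon})$, and Athreya and Margulis \cite{AM} for indefinite forms. Such theorems do not apply to any given form. Precise results on individual forms exist in the block-diagonal case, where the theta sum factorises (Jarn\'\i k \cite{Ja}, Divi\v s \cite{Di}). We know of no earlier unbounded saving for the forms of Definition \ref{def:ind}.

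\paragraph{Method and limitations}
A large theta sum produces a small integral vector $w$ in an exterior power. Schmidt's subspace theorem cannot be applied to $w$ directly, because the relevant linear forms depend on the real number $t$. We pass instead to one homogeneous component of a tensor power of $w$. There the inequalities are governed by a flag which depends on $Q$ alone.

Applying the subspace theorem to a large linear system, filtered by order of vanishing, is an idea of Faltings and W\"ustholz \cite{FW}, Evertse and Ferretti \cite{EF} and Corvaja and Zannier \cite{CZ}; see also McKinnon and Roth \cite{MR} and Ru and Vojta \cite{RV}. For the use of the subspace theorem along orbits in spaces of lattices, see Breuillard and de Saxc\'e \cite{BdS}. The usual difficulty is the exceptional set, which here could contain all the solutions. The new ingredients are the elimination of $t$ by the grading and Proposition \ref{prop:depth}. That proposition shows that \emph{every} rational subspace is in good position with respect to the flag, so that no exceptional set remains.

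We do not reach the exponent $g/2+\varepsilon$ that holds for almost all forms. Our constants are ineffective, as always with the subspace theorem. The degree $g^{13}$ has not been optimised, and matrices of square roots of primes are not covered. Some non-linear hypothesis is however necessary: Theorem \ref{thm:theta} is false if the entries of $Q$ are only linearly independent (Remark \ref{rem:linear}).

\paragraph{Article organization}
Section \ref{sec:lattices} recalls how theta sums are controlled by symplectic lattices. Section \ref{sec:flags} is algebraic and proves the estimate on flags. Section \ref{sec:height} deduces a bound for the height along the line $\R Q$. Section \ref{sec:equi} contains the proofs of the results stated above.

\section{Theta sums and symplectic lattices}\label{sec:lattices}

\subsection{The lattices}
For $t\in\R$ and $N\ge1$ we set
\[
\Lambda(t,N)=\bigl\{\bigl(q/N,\;N(p-tQq)\bigr): q,p\in\Z^g\bigr\}\subset\R^{2g}.
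\]
Let $\lambda_1\le\dots\le\lambda_{2g}$ be its successive minima for the Euclidean norm, and put
\[
\Delta(t,N)=\lambda_1\cdots\lambda_g .
\]
The quantity $\Delta^{-2}$ plays the role of the height function of \cite{CF}.

Since $Q$ is symmetric, $\Lambda(t,N)$ is the image of $\Z^{2g}$ under a symplectic matrix, hence is isometric to its dual. Mahler's transference theorem \cite[Ch.~VIII]{Ca} gives $\lambda_i\lambda_{2g+1-i}\asymp_g1$. In particular $\lambda_g\ll1\ll\lambda_{g+1}$, so that
\begin{equation}\label{eq:minima}
\Delta\ll1,\qquad \prod_{i=1}^{2g}\max(1,\lambda_i^{-1})\asymp\Delta^{-1}.
\end{equation}

\subsection{Smooth theta sums}
For $W\in C_c^\infty(\R^g)$ and $z,\ell\in\R^g$ let
\[
\theta_W(t,\ell,z;N)=\sum_{u\in\Z^g}W\Bigl(\frac{u-z}N\Bigr)\,e\bigl(tQ[u]+\ell\cdot u\bigr).
\]
The following lemma goes back to Davenport \cite{Da} and is used in this form in \cite{Go,BGHM}.

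\begin{lemma}\label{lem:weyl}
Uniformly in $t,\ell,z$ and $N\ge1$ we have
\[
|\theta_W(t,\ell,z;N)|\ll_W N^{g/2}\,\Delta(2t,N)^{-1/2}.
\]
\end{lemma}

\begin{proof}
Put $W_q(x)=W(x+q/N)\overline{W(x)}$. These functions form a bounded family in $C_c^\infty(\R^g)$ and vanish unless $|q|\ll N$. Expanding the square and applying Poisson summation in $u$, we get
\begin{align*}
|\theta_W|^2&\le\sum_{q\in\Z^g}\Bigl|\sum_{u\in\Z^g}W_q\Bigl(\frac{u-z}N\Bigr)e(2t\,Qq\cdot u)\Bigr|\\
&\ll N^g\sum_{|q|\ll N}\ \sum_{p\in\Z^g}\bigl(1+N|p-2tQq|\bigr)^{-2g-1}
\ll N^g\sum_{v\in\Lambda(2t,N)}(1+|v|)^{-2g-1}.
\end{align*}
A centred ball of radius $\rho\ge1$ contains $\ll\rho^{2g}\prod_i\max(1,\lambda_i^{-1})$ lattice points. Summing over dyadic $\rho$ and using \eqref{eq:minima} proves the lemma.
\end{proof}

\section{Flags in symplectic modules}\label{sec:flags}

\subsection{The module and its flags}

\paragraph{Operators}
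We write the vectors of $\C^{2g}$ as pairs $(q,p)$. For $X\in\Sym_g(\C)$ define elements of $\mathfrak{sp}_{2g}(\C)$ by
\[
E_X(q,p)=(0,Xq),\qquad F_X(q,p)=(Xp,0),\qquad H(q,p)=(-q,p).
\]
If $X$ is invertible, then $(E_X,H,F_{X^{-1}})$ is an $\mathfrak{sl}_2$-triple. For the standard Hermitian product we have $E_X^*=F_{\overline X}$.

\paragraph{Weight spaces}
Fix the integer
\begin{equation}\label{eq:n}
n=4g(g+1),
\end{equation}
and consider the $\mathfrak{sp}_{2g}(\C)$-module
\[
V=\Bigl({\textstyle\bigwedge^g}\C^{2g}\Bigr)^{\otimes n},
\]
with its standard Hermitian product and its standard integral lattice. Both $\bigwedge^g\C^{2g}$ and $V$ are graded by the number of $p$-factors in a basis vector. We denote by $v_s$ the component of degree $s$ of a vector $v$, and by $V_s$ the corresponding subspace of $V$. The operator $E_X$ raises the degree by one, $F_X$ lowers it by one, and $H=2s-ng$ on $V_s$.

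In this section we fix an integer $y$ with $0\le y\le ng/2$, and we put
\[
j=\frac{ng}2-y .
\]
Thus $H=-2y$ on $V_j$, and $j\le 2g^2(g+1)\le3g^3$.

\paragraph{Flags}
For $X\in\Sym_g(\C)$ we set
\[
\F_X^r=E_X^rV_{j-r}\subset V_j\qquad(r\ge0).
\]
This is a decreasing flag with $\F_X^0=V_j$ and $\F_X^r=0$ for $r>j$. It does not change when $X$ is multiplied by a non-zero scalar.

Suppose that $X$ is invertible, and decompose $V$ under the associated $\mathfrak{sl}_2$-triple. Let $V_j^{(s)}$ be the intersection of $V_j$ with the isotypic component of highest weight $2(y+s)$. By the representation theory of $\mathfrak{sl}_2$,
\begin{equation}\label{eq:sl2}
\F_X^r=\bigoplus_{s=r}^jV_j^{(s)},\qquad E_XF_{X^{-1}}=s(2y+s+1)\ \text{ on }V_j^{(s)} .
\end{equation}

\begin{definition}
The \emph{depth} of a non-zero subspace $T\subset V_j$ with respect to $X$ is
\[
\depth_X(T)=\frac1{\dim T}\sum_{r\ge1}\dim(T\cap\F_X^r).
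\]
\end{definition}

Call a basis $e_1,\dots,e_d$ of $T$ \emph{adapted} if it contains a basis of each $T\cap\F_X^r$. If $r_i$ is the largest $r$ with $e_i\in\F_X^r$, then $\depth_X(T)$ is the mean of the $r_i$.

A subspace is \emph{rational} if it is spanned by integral vectors. We set
\begin{equation}\label{eq:B}
B=\frac{g\,n\,(n+g+1)}{2(g+1)}=\frac{n^2}2\Bigl(1-\frac3{4(g+1)}\Bigr).
\end{equation}
The goal of this section is the following estimate.

\begin{proposition}\label{prop:depth}
If $Q$ is admissible, then every non-zero rational subspace $T\subset V_j$ satisfies
\[
\depth_Q(T)\le\sqrt{y^2+B}-y+g^{-2}.
\]
\end{proposition}

For comparison, the a priori bound is $j=ng/2-y$, whereas $\sqrt B<n$.

\subsection{Averaging over the unitary group}

\begin{lemma}\label{lem:casimir}
For every non-zero subspace $T\subset V_j$ there is an invertible $X\in\Sym_g(\C)$ with
\[
\depth_X(T)\le\sqrt{y^2+B}-y .
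\]
\end{lemma}

\begin{proof}
We consider the matrices $X=kk^\top$ with $k\in U(g)$. They are symmetric and unitary, so $F_{X^{-1}}=E_X^*$.

Let $(X_\alpha)$ be a real orthonormal basis of $\Sym_g(\C)$ for the product $\tr(XY^*)$, and write $E_\alpha=E_{X_\alpha}$. The action $X\mapsto kXk^\top$ of $U(g)$ on this $D$-dimensional space is unitary and irreducible, and the identity matrix has squared norm $g$. By Schur orthogonality,
\[
\int_{U(g)}(E_XE_X^*+E_X^*E_X)\,\D k=\frac gD\sum_\alpha(E_\alpha E_\alpha^*+E_\alpha^*E_\alpha)
\]
as operators on $V$, where $\D k$ is the Haar probability measure.

The elements $E_\alpha,E_\alpha^*$ are part of an orthonormal basis $(Z_i)$ of $\mathfrak{sp}_{2g}(\C)$ for the product $\tr_{\C^{2g}}(ZZ'^*)$. The operator $\Omega=\sum_iZ_iZ_i^*$ is the Casimir element of the trace form, and each of its terms is positive semi-definite on $V$. On an irreducible module of highest weight $(\mu_1,\dots,\mu_g)$ it acts by the scalar
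\[
\tfrac12\sum_{i=1}^g\mu_i\bigl(\mu_i+2(g+1-i)\bigr).
\]
All the weights of $V$ have coordinates of absolute value at most $n$. Hence
\[
\sum_\alpha(E_\alpha E_\alpha^*+E_\alpha^*E_\alpha)\le\Omega\le\tfrac12\,g\,n\,(n+g+1).
\]
On $V_j$ we have $E_XE_X^*-E_X^*E_X=H=-2y\le0$. Since $g/(2D)=1/(g+1)$, we conclude that
\[
\int_{U(g)}E_XE_X^*\,\D k\le\frac12\int_{U(g)}(E_XE_X^*+E_X^*E_X)\,\D k\le B\qquad\text{on }V_j .
\]

Let $\Pi$ be the orthogonal projection onto $T$ and let $d=\dim T$. By the last inequality there is $k$ such that $\tr(\Pi E_XE_X^*)\le Bd$. For this $X$, choose an orthonormal adapted basis $e_1,\dots,e_d$ of $T$. The operator $E_XE_X^*$ is Hermitian, so \eqref{eq:sl2} gives $\langle E_XE_X^*e_i,e_i\rangle\ge r_i(2y+r_i)$. By convexity, the mean $\bar r$ of the $r_i$ satisfies $\bar r(2y+\bar r)\le B$. This is the stated bound.
\end{proof}

\subsection{Specialisation to an algebraic matrix}
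We shall use the following inequality of Waldschmidt \cite{Wa} and Skoda \cite{Sk}. It also follows from the containment theorem for symbolic powers of Ein, Lazarsfeld and Smith \cite{ELS}.

\begin{theorem}[Waldschmidt, Skoda]\label{thm:WS}
Let $\Sigma\subset\mathbb P^h(\C)$ be a finite set on which no non-zero form of degree at most $m$ vanishes. A non-zero form that vanishes to order at least $\nu$ at each point of $\Sigma$ has degree at least $\nu m/h$.
\end{theorem}

\begin{lemma}\label{lem:special}
Let $Q$ be $m$-independent, with $m\ge g$, and let $T\subset V_j$ be a non-zero rational subspace. For every invertible $X\in\Sym_g(\C)$,
\[
\depth_Q(T)\le\depth_X(T)+\frac{Dgj^2}m .
\]
\end{lemma}

\begin{proof}
Fix $r$ with $1\le r\le j$. For a symmetric matrix $Y$, with adjugate $\operatorname{adj}Y$, consider the endomorphism of $V_j$
\[
P(Y)=\prod_{s=r}^j\bigl(E_YF_{\operatorname{adj}Y}-s(2y+s+1)\det Y\bigr).
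\]
Its entries are forms in $Y$ with rational coefficients, all of degree $g(j-r+1)\le gj$. The numbers $s(2y+s+1)$, $s\ge0$, are distinct. Hence \eqref{eq:sl2} shows that $\ker P(Y)=\F_Y^r$ whenever $Y$ is invertible.

Write the restriction of $P(Y)$ to $T$ as a matrix in rational bases. Let $\rho$ be its generic rank and let $\rho-\nu$ be its rank at $Y=Q$. The rank at $Y=X$ is at most $\rho$, so
\begin{equation}\label{eq:nu}
\dim(T\cap\F_Q^r)\le\dim(T\cap\F_X^r)+\nu .
\end{equation}
Suppose that $\nu\ge1$, and let $G(Y)$ be a $\rho\times\rho$ minor which is not identically zero. It is a rational form of degree at most $gj\dim T$. The corresponding submatrix has corank at least $\nu$ at $Q$, so $G$ vanishes to order at least $\nu$ at $Q$. Being rational, it does so at every point of the Galois orbit $\Sigma$ of $[Q]\in\mathbb P^{D-1}$.

The space of forms of a given degree vanishing on $\Sigma$ is defined over $\Q$. By $m$-independence it is zero in degrees at most $m$. Theorem \ref{thm:WS} now gives $\nu\le Dgj\dim T/m$. Summing \eqref{eq:nu} over $r$ proves the lemma.
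\end{proof}

\paragraph{Proof of Proposition \ref{prop:depth}}
We combine Lemmas \ref{lem:casimir} and \ref{lem:special}, with $m=g^{13}$. Since $D\le g^2$, $j\le3g^3$ and $g\ge3$, we have $Dgj^2/m\le9g^{-4}\le g^{-2}$. \qed

\section{Diophantine bound for the height}\label{sec:height}

We use the subspace theorem in its original form \cite[Ch.~VI]{Sch80}.

\begin{theorem}[Schmidt]\label{thm:subspace}
Let $L_1,\dots,L_d$ be linearly independent linear forms in $d\ge2$ variables with algebraic coefficients, and let $\varepsilon>0$. The non-zero solutions $x\in\Z^d$ of
\[
|L_1(x)\cdots L_d(x)|<\|x\|^{-\varepsilon}
\]
lie in finitely many proper rational subspaces.
\end{theorem}

The main result of this section bounds the height of all the lattices $\Lambda(t,N)$ at once.

\begin{theorem}\label{thm:height}
Let $Q$ be admissible, let $0\le A\le g^2/2$ and let $0<c<1$. There exist $\kappa<\sqrt{2(A+1)}$ and $N_0$ such that
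\[
\Delta(t,N)\ge N^{-\kappa}\qquad\text{for all }N\ge N_0\text{ and }\ cN^{-1}\le|t|\le c^{-1}N^A .
\]
\end{theorem}

In the rest of this section $Q$, $A$ and $c$ are as in the theorem, and implied constants may depend on them.

\subsection{Choice of the weight}
Put $\tau=A+2$, so that $\tau\le g^2$, and consider
\[
f(y)=2y+\tau\bigl(\sqrt{y^2+B}-y\bigr)\qquad(y\ge0).
\]
We have $f'\le2$, and at the point $y_*=A\sqrt B/(2\sqrt{A+1})$ the value of $f$ is $2\sqrt{B(A+1)}$. We choose $y=\lceil y_*\rceil$. Since $B\le n^2/2$ and $A\le g^2/2$, we have $y_*\le ng/4$, so $y\le ng/2$ and Section \ref{sec:flags} applies. We set
\[
\kappa_0=\frac{f(y)+1}n\le\frac{2\sqrt{B(A+1)}+3}n .
\]
By \eqref{eq:n} and \eqref{eq:B},
\[
n\sqrt{2(A+1)}-2\sqrt{B(A+1)}\ge n\sqrt{2(A+1)}\cdot\frac3{8(g+1)}\ge\frac{3\sqrt2}2\,g>3 .
\]
Hence $\kappa_0<\sqrt{2(A+1)}$, and we fix $\kappa$ strictly between these two numbers. By Proposition \ref{prop:depth},
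\begin{equation}\label{eq:budget}
2y+\tau\,\depth_Q(T)\le n\kappa_0
\end{equation}
for every non-zero rational subspace $T\subset V_j$. In particular $2y\le n\kappa_0$.

\subsection{The integral vector attached to a lattice}
Let $cN^{-1}\le|t|\le c^{-1}N^A$ and write $\Delta=\Delta(t,N)$. Choose linearly independent $(q_a,p_a)\in\Z^{2g}$, $1\le a\le g$, whose images in $\Lambda(t,N)$ have lengths $\lambda_1,\dots,\lambda_g$. We define
\[
w=\bigwedge_{a=1}^g(q_a,p_a),\qquad x=x(t,N)=(w^{\otimes n})_j\in V_j .
\]
Both vectors are integral, and $w\ne0$. Let
\[
\widetilde w=\exp(-tE_Q)\,w=\bigwedge_{a=1}^g(q_a,\;p_a-tQq_a).
\]
The map $(q,p)\mapsto(q/N,Np)$ multiplies the component of degree $s$ by $N^{2s-g}$. It sends $\widetilde w$ to a vector of norm at most $\Delta$. Therefore
\begin{equation}\label{eq:wtilde}
\|\widetilde w_s\|\le\Delta\,N^{g-2s}\qquad(0\le s\le g).
\end{equation}

\begin{lemma}\label{lem:forms}
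We have $\|x\|\ll N^{2y+\tau j}$. If a linear form $L$ on $V_j$ vanishes on $\F_Q^{r+1}$, then
\[
|L(x)|\ll_L\Delta^n\,N^{2y+\tau r}.
\]
\end{lemma}

\begin{proof}
From $w^{\otimes n}=\exp(tE_Q)\,\widetilde w^{\otimes n}$ we obtain
\[
x=\sum_{s=0}^j\frac{t^s}{s!}\,E_Q^s\,(\widetilde w^{\otimes n})_{j-s}.
\]
The term of index $s$ belongs to $\F_Q^s$. By \eqref{eq:wtilde} its norm is
\[
\ll|t|^s\Delta^nN^{ng-2(j-s)}\ll\Delta^nN^{2y+\tau s}.
\]
The form $L$ kills the terms with $s>r$, which gives the second claim. The first follows because $\Delta\ll1$.
\end{proof}

The vector $x$ may vanish, but only when the desired bound already holds.

\begin{lemma}\label{lem:zero}
If $x=0$, then $\Delta\gg N^{-\kappa_0}$.
\end{lemma}

\begin{proof}
The set of degrees $s$ with $w_s\ne0$ is an interval of integers $[k,k']$. Indeed, by the exchange lemma, any two non-zero Pl\"ucker coordinates of $w$ are joined by a chain of non-zero coordinates, each obtained from the previous one by changing a single index. Such a change alters the degree by at most one.

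The tensors $w_{s_1}\otimes\dots\otimes w_{s_n}$ are mutually orthogonal, so $x\ne0$ whenever $nk\le j\le nk'$. Two cases remain.

Suppose that $j<nk$. Since $E_Q$ raises the degree, $\widetilde w_k=w_k$, and this is a non-zero integral vector. By \eqref{eq:wtilde},
\[
\Delta\ge N^{2k-g}\ge N^{-2y/n}\ge N^{-\kappa_0}.
\]

Suppose that $j>nk'$, so that $k'<g/2$. Consider
\[
\widehat w=\exp(-t^{-1}F_{Q^{-1}})\,w=\bigwedge_{a=1}^g\bigl(q_a-t^{-1}Q^{-1}p_a,\;p_a\bigr).
\]
We have $|q_a|\le\lambda_aN$, $|p_a-tQq_a|\le\lambda_a/N$ and $|t|N\ge c$. It follows that
\[
|q_a-t^{-1}Q^{-1}p_a|\ll\frac{\lambda_a}{|t|N},\qquad|p_a|\ll\lambda_a|t|N,
\]
and hence that $\|\widehat w_s\|\ll\Delta(|t|N)^{2s-g}$. Since $F_{Q^{-1}}$ lowers the degree, $\widehat w_{k'}=w_{k'}$ is a non-zero integral vector. Thus $1\ll\Delta(|t|N)^{2k'-g}\ll\Delta$.
\end{proof}

\paragraph{Proof of Theorem \ref{thm:height}}
Suppose that there is a sequence of pairs $(t,N)$ in the stated range, with $N\to\infty$ and $\Delta(t,N)<N^{-\kappa}$. Since $\kappa>\kappa_0$, Lemma \ref{lem:zero} allows us to assume that $x(t,N)\ne0$ for all its terms.

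Among the rational subspaces of $V_j$ which contain $x(t,N)$ for infinitely many terms, choose one, $T$, of minimal dimension $d\ge1$. We discard the other terms.

The subspaces $T\cap\F_Q^r$ are defined over the field of real algebraic numbers. Choose an adapted basis $e_1,\dots,e_d$ of $T$ over this field, and let $L_1,\dots,L_d$ be the dual basis. The form $L_i$ vanishes on $T\cap\F_Q^{r_i+1}$, so it extends to a linear form on $V_j$ vanishing on $\F_Q^{r_i+1}$. These forms do not depend on $t$ or $N$. By Lemma \ref{lem:forms} and \eqref{eq:budget},
\[
\prod_{i=1}^d|L_i(x)|\ll\Bigl(\Delta^nN^{2y+\tau\depth_Q(T)}\Bigr)^d\le N^{-dn(\kappa-\kappa_0)}.
\]

If $d=1$ this is impossible for large $N$, since $x$ is a non-zero integral vector of $T$. Let $d\ge2$. As $\|x\|$ is bounded by a fixed power of $N$, there is $\varepsilon>0$ such that $\prod_i|L_i(x)|<\|x\|^{-\varepsilon}$ for all large $N$. We apply Theorem \ref{thm:subspace} to the lattice of integral vectors of $T$. It shows that infinitely many terms lie in one proper rational subspace of $T$, which contradicts the minimality of $d$. \qed

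\section{Equidistribution}\label{sec:equi}

\subsection{Theta sums}

\begin{proposition}\label{prop:theta}
Let $Q$ be admissible, $0\le A\le g^2/2$ and $c>0$. There is $\eta>0$ such that, for every $W\in C_c^\infty(\R^g)$,
\[
|\theta_W(t,\ell,z;N)|+|S(tQ,\ell;N)|\ll_{Q,A,c,W}N^{\frac g2+\sqrt{\frac{A+1}2}-\eta},
\]
uniformly in $N\ge1$, $\ell,z\in\R^g$ and $cN^{-1}\le|t|\le N^A$.
\end{proposition}

\begin{proof}
For bounded $N$ there is nothing to prove. For large $N$, Lemma \ref{lem:weyl} and Theorem \ref{thm:height} give $\theta_W\ll N^{(g+\kappa)/2}$, where $\kappa/2<\sqrt{(A+1)/2}$.

To treat the sharp cut-off, take $W$ equal to $1$ on $[0,1]^g$. On $\Z^g$, the indicator function of $[0,N]^g$ equals $\int_{[0,1]^g}K(\xi)e(\xi\cdot u)\,\D\xi$, where $K$ is a product of Dirichlet kernels and $\|K\|_1\ll(\log2N)^g$. Hence
\[
S(tQ,\ell;N)=\int_{[0,1]^g}K(\xi)\,\theta_W(t,\ell+\xi,0;N)\,\D\xi\ll N^{(g+\kappa)/2}(\log2N)^g .
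\]
The proposition follows.
\end{proof}

\paragraph{Proof of Theorem \ref{thm:theta}}
For $A\le g^2/2$ this is contained in Proposition \ref{prop:theta}. For larger $A$ the stated exponent exceeds $g$, and the bound is trivial. \qed

\begin{remark}\label{rem:linear}
Linear independence of the entries of $Q$ does not suffice. Let $v\in\R^g$ be an algebraic vector such that $1$ and the products $v_av_b$ $(a\le b)$ are linearly independent over $\Q$. The entries of $Q=I+vv^\top$ are then linearly independent, and $e(Q[u])=e((v\cdot u)^2)$ on $\Z^g$.

By the pigeonhole principle, some interval $[s_0,s_0+1]$ contains $v\cdot u$ for $\gg N^{g-1}$ points $u\in\Z^g\cap[0,N]^g$. Let $\psi\in C_c^\infty(\R)$ be non-negative and equal to $1$ on $[0,1]$. By Fourier inversion, $\psi(s)=\int\phi(\xi)\,e(s^2+\xi s)\,\D\xi$ for a Schwartz function $\phi$. Summing over $s=v\cdot u-s_0$ gives $\sup_\ell|S(Q,\ell;N)|\gg N^{g-1}$. For $g\ge4$ this violates the bound of Theorem \ref{thm:theta} with $A=0$.
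\end{remark}

\subsection{Values of quadratic forms}
From now on $g\ge4$, and we take
\[
A=\frac{g-\sqrt g}2,\qquad\sigma=\frac{g+\sqrt g}2 .
\]
Then $g-A=\sigma$. Since $\sqrt g\ge2$, we also have $\frac g2+\sqrt{(A+1)/2}\le\sigma$. Thus Proposition \ref{prop:theta} bounds the theta sums by $N^{\sigma-\eta}$.

\paragraph{Proof of Theorem \ref{thm:disc}}
By the Erd\H os--Tur\'an inequality \cite[Ch.~1]{Mo} and Proposition \ref{prop:theta}, the error is
\[
\ll N^{g-A}+\sum_{1\le h\le N^A}\frac{|S(hQ,h\ell;N)|}h\ll N^\sigma+N^{\sigma-\eta}\log2N\ll N^\sigma. \qed
\]

\paragraph{Proof of Theorem \ref{thm:count}}
We follow the Fourier method of \cite{BG,BGHM}. By linearity we may assume that $W\ge0$. We may also assume that $|a|,|b|\ll N^2$.

Let $\chi^-\le\mathbf 1_{[a,b]}\le\chi^+$ be Selberg's minorant and majorant \cite{Va}. They are continuous and integrable, their Fourier transforms are supported in $[-N^A,N^A]$, and $\int(\chi^+-\chi^-)=2N^{-A}$. Consequently
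\[
|\widehat{\chi^\pm}(t)|\ll\min(N^2,|t|^{-1}).
\]
Put
\[
\theta(t)=\sum_{u\in\Z^g}W\Bigl(\frac{u-z}N\Bigr)e(tQ[u-z]),\qquad
\vartheta(t)=\int_{\R^g}W\Bigl(\frac xN\Bigr)e(tQ[x])\,\D x .
\]
By Fourier inversion, the sum in the theorem lies between the two numbers $\int\widehat{\chi^\pm}\,\theta\,\D t$, and the integral lies between the two numbers $\int\widehat{\chi^\pm}\,\vartheta\,\D t$.

Since $Q$ is non-degenerate, the Fourier transform of $e(tQ[x])$ has constant modulus $|\det(2tQ)|^{-1/2}$. Therefore $|\vartheta(t)|\ll\min(N^g,|t|^{-g/2})$, and
\[
\Bigl|\int(\widehat{\chi^+}-\widehat{\chi^-})\,\vartheta\,\D t\Bigr|\le2N^{-A}\int|\vartheta|\,\D t\ll N^{g-2-A}\le N^\sigma .
\]
It remains to show that $\int|\widehat{\chi^\pm}|\,|\theta-\vartheta|\,\D t\ll N^\sigma$. Choose $c>0$ so small that $|2cQx|\le\frac12$ on the support of $W$.

For $|t|\le c/N$, Poisson summation gives
\[
|\theta(t)-\vartheta(t)|\le N^g\sum_{p\in\Z^g\setminus\{0\}}\Bigl|\int W(x)\,e\bigl(N(tN\,Q[x]-p\cdot x)\bigr)\,\D x\Bigr| .
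\]
The gradient of $tN\,Q[x]-p\cdot x$ has norm at least $|p|/2$ on the support of $W$, and its higher derivatives are bounded. Repeated integration by parts shows that $\theta(t)-\vartheta(t)=O(1)$. This range contributes $O(N)$.

For $c/N\le|t|\le N^A$ we have $|\vartheta(t)|\ll N^{g/2}$. Moreover $|\theta(t)|=|\theta_W(t,-2tQz,z;N)|\ll N^{\sigma-\eta}$ by Proposition \ref{prop:theta}. This range contributes $O\bigl((N^{g/2}+N^{\sigma-\eta})\log2N\bigr)$, which is $O(N^\sigma)$. \qed

\paragraph{Proof of Corollary \ref{cor:values}}
If $Q$ is positive definite, we apply Theorem \ref{thm:count} with $N=R$, with $[a,b]=[0,R^2]$, and with $W$ equal to $1$ on $\{Q\le1\}$.

If $Q$ is indefinite, we take $z=0$ and a function $W\ge0$ supported in $\{0<|x|\le1\}$ which is positive at some point of the cone $\{Q=0\}$. The gradient of $Q$ does not vanish at that point. By the co-area formula there is $c>0$ such that
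\[
\int_{a\le Q[x]\le b}W(x/N)\,\D x\gg(b-a)N^{g-2}\qquad\text{for }[a,b]\subset[-cN^2,cN^2].
\]
If $b-a=CN^{\sigma+2-g}$ with $C$ large, this exceeds the error term of Theorem \ref{thm:count}, and the sum there is positive. Since $\sigma+2-g=2-(g-\sqrt g)/2$, the corollary is proved. \qed

\end{document}
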